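# One boundary patch determines a time-dependent Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Schrödinger equation on a compact manifold, with a time-dependent metric and real time-dependent magnetic and electric potentials. Assume the coefficients are smooth in space and Gevrey 2 in time. We prove that the Dirichlet-to-Neumann map on any open piece of the boundary, over any time interval, determines the manifold and all coefficients on that interval, up to gauge. There is no condition on the geodesics, and nothing is assumed known near the boundary. For the semilinear equation we also recover the Taylor series of an arbitrary smooth nonlinear potential.

## 1. Introduction

### Setting

A *system* consists of:

- a compact connected smooth manifold $M$ of dimension $n\ge2$ with nonempty boundary;
- a smooth positive density $\mu$ on $M$;
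- a Riemannian metric $g(t)$, a real one-form $A(t)$ and a real function $V(t)$, all smooth on $[0,T]\times M$, with

$$\|\partial_t^k(g^{-1},A,V)(t)\|_{C^3(M)}\le C^{k+1}k!^2\qquad(k\ge0,\ 0\le t\le T).\tag{1}$$

The class (1) contains all smooth time-independent coefficients. It is not quasianalytic: it allows perturbations supported in any small ball of space-time.

Put $d_A=d+iA$. Define the Hamiltonian $H(t)$ and the conormal derivative $Nu=(\partial_\nu+iA(\nu))u\;\iota_\nu\mu$ by

$$\int_M (Hu)\bar v\,\mu=\int_M\big(\langle d_Au,d_Av\rangle_{g(t)}+Vu\bar v\big)\mu-\int_{\partial M}(Nu)\bar v .$$

Let $P=i\partial_t-H(t)$, and let $\Gamma\subset\partial M$ be nonempty and open. For $f\in C_c^\infty((0,T)\times\Gamma)$, let $u^f$ solve $Pu=0$, $u|_{\partial M}=f$, $u(0)=0$. The local Dirichlet-to-Neumann map is

$$\Lambda f=Nu^f|_{(0,T)\times\Gamma}.$$

Two systems *share* $\Gamma$ if open subsets of their boundaries are identified with $\Gamma$ by diffeomorphisms.

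### Results

**Theorem 1.** *Let two systems share $\Gamma$, and suppose $\Lambda_1=\Lambda_2$. Then there are a smooth family of diffeomorphisms $\Phi_t:M_1\to M_2$, $0<t<T$, and a smooth nowhere vanishing function $b$ on $(0,T)\times M_1$ such that*

$$\Phi_t|_\Gamma=\mathrm{id},\qquad b|_{(0,T)\times\Gamma}=1,\qquad g_1(t)=\Phi_t^*g_2(t).$$

*The operators $W(t)u=b(t)\,(u\circ\Phi_t)$ are unitary from $L^2(\mu_2)$ to $L^2(\mu_1)$. They satisfy $P_1W=WP_2$, and $N_1W=N_2$ on $\Gamma$.*

Conversely, the existence of such a $W$ implies $\Lambda_1=\Lambda_2$. So the theorem describes exactly what the data determine.

Next consider

$$Pu=G(t,x,u)\,u,\qquad u|_{\partial M}=\varepsilon f,\qquad u(0)=0,\tag{2}$$

where $G\in C^\infty([0,T]\times M\times\mathbb C;\mathbb C)$ and $G(t,x,0)=0$. The function $G$ need not be real, Gevrey or holomorphic.

**Theorem 2.** *Let two systems with nonlinearities $G_1,G_2$ share $\Gamma$. Suppose that, for every $f\in C_c^\infty((0,T)\times\Gamma)$ and all sufficiently small $\varepsilon$, the small solutions of (2) have the same conormal derivative on $(0,T)\times\Gamma$. Then the conclusion of Theorem 1 holds, and*

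$$G_1(t,x,b(t,x)z)\quad\text{and}\quad G_2(t,\Phi_t(x),z)$$

*have the same Taylor series in $(z,\bar z)$ at $z=0$. They are equal if both are real analytic in $z$.*

**Corollary 3.**

(a) *On a bounded smooth connected domain in $\mathbb R^n$, consider the equations of Kumar, Liu and Vashisth [14],*
$$i\partial_tu-(-i\nabla+A_j)^2u+q_j(t,x,u)=0,\qquad j=1,2.$$
*Here $q_j$ is smooth, entire in $u$, and zero at $u=0$. Assume that $A_j$ and $\partial_uq_j|_{u=0}$ are real and satisfy (1). If the local data on $\Gamma$ agree, then*
$$A_2=A_1-ib^{-1}\nabla b,\qquad q_2(t,x,z)=b^{-1}q_1(t,x,bz)+ib^{-1}(\partial_tb)z$$
*for a smooth $b$ with $|b|=1$ and $b|_\Gamma=1$. If also $\nabla\cdot A_1=\nabla\cdot A_2$, and $A_1\cdot\nu=A_2\cdot\nu$ on $\Gamma$, then $A_1=A_2$ and $q_1=q_2$.*

(b) *Let a bounded smooth connected domain $\Omega(t)\subset\mathbb R^n$ move by embeddings that are Gevrey 2 in $t$ in every $C^m$ norm. Suppose the embeddings are known and stationary near a boundary patch $\Gamma$. Then the local Dirichlet-to-Neumann map of $i\partial_t+\Delta$ determines $\Omega(t)$ for $0<t<T$, including any moving obstacles.*

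### Previous results

For time-independent coefficients, arbitrary manifolds are recovered by the boundary control method of Belishev and Kurylev [2, 11], which rests on Tataru's unique continuation theorem [22]. Eskin [8] extended that method to wave equations with coefficients analytic in time, under a geometric control condition. A solution of the elliptic one-patch problem was recently announced in [19]. Time-dependent coefficients prevent a reduction to that problem.

For the Schrödinger equation with time-dependent coefficients, the best results known to me are the following.

- **Known geometry, data on the whole outer boundary.** Eskin [7] and Kian–Soccorsi [12] treat Euclidean domains, and Kian–Tetlow [13] treat simple manifolds. Lassas, Oksanen, Sahoo, Salo and Tetlow [18] treat a nonlinear equation on manifolds satisfying a condition on intersecting geodesics, with measurements in a full boundary collar.
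- **Observation on an arbitrary patch.** Bellassoued–Ben Fraj [3], Lai–Lu–Zhou [16], Lai–Uhlmann–Yan [17], Kumar–Liu–Vashisth [14] and Arrepu–Zhou [1] work in Euclidean domains. They assume that the coefficients are already known near the *entire* boundary.
- **Time-dependent metrics.** Jia [10] recovers non-trapping metrics on $\mathbb R^n$ from the scattering map, under a further hypothesis coming from boundary rigidity.

Theorems 1 and 2 remove the geometric hypotheses and the knowledge near the boundary. They confine inputs as well as observations to $\Gamma$, and they recover the manifold and its time-dependent metric.

The price is that the linear part must be self-adjoint and satisfy (1). The earlier results allow non-Gevrey time dependence, and [14] allows a complex linear potential, so they are not formally contained in ours. I do not settle those two cases.

Gevrey 2 is the weakest regularity in which unique continuation from an arbitrary open set is known on a general manifold. That result is due to Filippas, Laurent and Léautaud [9], for time-independent metrics. Local unique continuation fails for smooth complex potentials; see the Lascar–Zuily examples discussed in [9]. Corollary 9 below gives a global version for time-dependent metrics.

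### Method

Equal data produce unitary operators $W(t)$ that intertwine the two evolutions. The main new step, Proposition 8, shows that the support of the kernel of *any* bounded intertwiner is a 1-Lipschitz correspondence between the two manifolds. Such a correspondence, if it is one-to-one on $\Gamma$, is the graph of an isometry.

To prove Proposition 8 we continue both evolutions to imaginary time and transfer Gaussian decay from one manifold to the other. We then convert decay into vanishing, with an asymptotically sharp constant.

Several ingredients are borrowed:

- almost analytic extensions [5], also used in [9];
- the passage from Schrödinger to heat equations (compare [21]);
- Davies' weighted estimate [4] and Gaussian-type Carleman weights (compare [6]);
- Blagoveshchenskii's identity and boundary distance functions (see [11]);
- higher-order linearization [15].

## 2. Real and imaginary time

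We write $1_X$ for multiplication by an indicator function, and $d_t$ for the intrinsic distance of $g(t)$.

### The forward problem

We use standard facts on evolution equations [20, Ch. 5]. The operators $H(t)$ are self-adjoint on the fixed domain $D=H^2\cap H^1_0$. They generate a unitary propagator $U(t,s)$ that preserves $D$. A *free solution* is a function $v(t)=U(t,0)\phi$ with $\phi\in L^2$.

Let $\mathcal X^k$ consist of the functions in $\bigcap_{j\le k}C^j([0,T];H^{2k-2j})$ whose time derivatives of order at most $k$ vanish at $t=0$. The solution operator of $Pu=F$, with zero initial and boundary values, is bounded on $\mathcal X^k$. To see this, differentiate in $t$ and use ellipticity to bound $\|\partial_t^ju\|_{H^2}$ by the source and the $L^2$ norms of time derivatives of order at most $j+1$. Then apply Gronwall's lemma and elliptic regularity.

Thus $u^f$ is smooth. For large $k$, the contraction principle in $\mathcal X^k$ gives the small solution of (2). It satisfies $u=\varepsilon u^f+O(\varepsilon^2)$ in $C^2$.

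Green's formula gives

$$\frac d{dt}\langle u,v\rangle=i\int_{\partial M}\big((Nu)\bar v-u\overline{Nv}\big)-i\langle Pu,v\rangle+i\langle u,Pv\rangle .\tag{3}$$

### Almost analytic extension

Write $\zeta=h+it$ and $\bar\partial=\partial_h+i\partial_t$.

**Lemma 4.** *Let $a(t)$ be Banach-space valued, with $\|a^{(k)}\|\le CR^kk!^2$. There is a $C^1$ function $\tilde a$ with $\tilde a(it)=a(t)$ and*
$$\|\bar\partial\tilde a(h+it)\|\le C'e^{-1/(8R|h|)}.$$
*It vanishes for $t\notin\operatorname{supp}a$.*

*Proof.* Take $\chi\in C_c^\infty(-1,1)$ equal to 1 on $[-\frac12,\frac12]$. Put $\chi_k(h)=\chi(4Rkh)$ and
$$\tilde a=\sum_{k\ge0}\frac{(-ih)^k}{k!}a^{(k)}(t)\chi_k(h).$$
The $k$th term and its first derivatives are $O((k+1)^24^{-k})$. Moreover
$$\bar\partial\tilde a=\sum_k\frac{(-ih)^k}{k!}\big[ia^{(k+1)}(\chi_k-\chi_{k+1})+a^{(k)}\chi_k'\big].$$
These terms obey the same bound, and they vanish unless $k+1\ge1/(8R|h|)$. ∎

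Apply the lemma to $H(t)$, in the space of second-order operators with $C^2$ coefficients. We obtain $\mathcal H(\zeta)$ and $c>0$ with
$$\mathcal H(h+it)=H(t)+O(h),\qquad \bar\partial\mathcal H=O(e^{-c/h}).$$

For $0\le h\le h_0$, with $h_0$ small, these operators are uniformly sectorial with domain $D$. The Sobolevskii–Tanabe theorem [20, §5.6] provides, for each $t$, a propagator $E_t(h,s)$ for
$$\partial_hu+\mathcal H(h+it)u=0 .$$
It is uniformly bounded on $L^2$ and on $D$, and $\|E_t(h,s)\|_{L^2\to D}\le C/(h-s)$. Set
$$E_t(h)=E_t(h,0),\qquad \mathcal U(h+it)=E_t(h)U(t,0).$$

**Lemma 5.** *The family $\mathcal U$ is bounded and strongly continuous for $h\ge0$. For $h>0$ it is strongly $C^1$ and locally Lipschitz in norm. Moreover,*
$$\|\bar\partial\,\mathcal U(h+it)\|\le Ce^{-c/h},\tag{4}$$
$$\|1_XE_t(h)1_Y\|\le Ce^{-d_t(X,Y)^2/4h}.\tag{5}$$

*Proof.* For $\phi\in D$, Duhamel's formula applied to difference quotients in $t$ and in $h$ gives
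$$\partial_tE_t(h)\phi=-\int_0^hE_t(h,s)\,\partial_t\mathcal H(s+it)\,E_t(s)\phi\,ds,$$
$$\partial_hE_t(h)\phi=-E_t(h)H(t)\phi-\int_0^hE_t(h,s)\,\partial_s\mathcal H(s+it)\,E_t(s)\phi\,ds.$$
Since $i\partial_tU(t,0)=H(t)U(t,0)$ on $D$, it follows that
$$\bar\partial\,\mathcal U(h+it)\phi=-\int_0^hE_t(h,s)\,\bar\partial\mathcal H(s+it)\,\mathcal U(s+it)\phi\,ds .$$
The norm of the right side is at most $C\|\phi\|\int_0^hs^{-1}e^{-c/s}ds$, which proves (4). Also $\|\partial_h\mathcal U\|\le C/h$. The regularity assertions follow by density of $D$.

For (5), let $v=e^{\lambda d_t(\cdot,Y)}E_t(h)1_Y\phi$. Integrating by parts and using $\mathcal H=H(t)+O(h)$ gives
$$\tfrac12\partial_h\|v\|^2+\tfrac12\|d_Av\|^2\le\big((1+Ch)\lambda^2+C\big)\|v\|^2 .$$
So the left side of (5) is at most $C\exp(-\lambda d_t(X,Y)+\lambda^2h+C\lambda^2h^2)$. Take $\lambda=d_t(X,Y)/2h$. ∎

## 3. Two lemmas on Gaussian decay

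The first lemma moves decay across a thin strip without changing the exponent. Derivatives in it are distributional.

**Lemma 6.** *Let $J$ be an open interval, let $a,\delta>0$, and put $\Pi=\{|w|<\delta,\ \operatorname{Re}w>0\}$. Assume:*

1. *$F_t(w)$ is continuous on $J\times\overline\Pi$, with $|F_t|\le1$ and $|\bar\partial_wF_t|\le e^{-a/\operatorname{Re}w}$.*
2. *For each $0<h<\delta$ there is a continuous function $K_h$ on $[0,h]+iJ$ with*
$$|K_h|\le1,\quad|\bar\partial K_h|\le e^{-a/h},\quad|K_h(it)|\le e^{-a/h},\quad K_h(h+it)=F_t(h).$$

*Then $|F_t(h)|\le C(a,\delta)e^{-a/h}$ for $t\in J$ and $0<h<\delta$.*

*Proof.* Let $\varphi\in C_c^\infty(J)$ be Gevrey of order $3/2$, with $\|\varphi\|_{L^1}=1$. Lemma 4 applies to $\varphi$ with every $R>0$. Hence we may arrange $\bar\partial\tilde\varphi=O(e^{-a/|h|})$.

Put $F^\varphi(w)=\int F_t(w)\varphi(t)\,dt$. Stokes' formula gives
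$$F^\varphi(h)=\int K_h(it)\tilde\varphi(it-h)\,dt+\iint_{[0,h]+iJ}\bar\partial\big[K_h(\zeta)\tilde\varphi(\zeta-h)\big]=O_\varphi(e^{-a/h}).$$

We now remove the dependence on $\varphi$. Since $\operatorname{Re}(1/w)\le1/\operatorname{Re}w$, we have $|\bar\partial(e^{a/w}F^\varphi)|\le1$ on $\Pi$. The Cauchy transform gives a continuous $v$ with $|v|\le C(\delta)$ such that $e^{a/w}F^\varphi-v$ is holomorphic in $\Pi$.

This holomorphic function is $O(e^{a/|w|})$. It is bounded on the real axis, and it is bounded by $C(a,\delta)$ on $\partial\Pi\setminus\{0\}$. The Phragmén–Lindelöf theorem, applied in each quarter disc, shows that it is bounded. The maximum principle then bounds it by $C(a,\delta)$. Finally let $\varphi$ tend to a Dirac mass. ∎

The second lemma is a converse to (5) at small depth. It is essential that $\kappa$ can be arbitrarily close to 1.

Embed $M$ in a closed manifold and extend $g(t)$ smoothly. Let $\hat B_t(z,R)$ denote balls in that manifold. Fix $R_0$ smaller than a quarter of all its injectivity radii.

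**Lemma 7.** *Let $\kappa>1$ and $0<R_1\le R_0$. There is $r_0>0$ with the following property, for all $t$, all $z$, all $R\in[R_1,R_0]$ and all $0<r<r_0$. If $\phi\in L^2(M)$ and $u(h)=E_t(h)\phi$ satisfies*
$$\|u(h)\|_{L^2(M\cap\hat B_t(z,R))}+\|\partial_\nu u(h)\|_{L^2(\partial M\cap\hat B_t(z,R+2r))}=O(e^{-\kappa^2r^2/4h})\tag{6}$$
*as $h\to0$, then $\phi=0$ on $M\cap\hat B_t(z,R+r)$.*

*Proof.* **Step 1: the weight.** For $\alpha>0$, let $m(\xi)$ be the inverse of the increasing function $\xi=\frac12m\log(m/\alpha)$, $m>\alpha/e$. Then
$$m'=\frac m{\xi+m/2}>0,\qquad(\xi+m)m'-m=\tfrac12mm'>0 .$$

Let $\Psi$ solve $\Psi'=\sqrt{\Psi+m(\Psi)}$ with $\Psi(0)=0$. It is increasing and convex. As $\alpha\to0$ we have $m(\xi)\to0$ for $\xi>0$, so
$$\int_0^{\kappa^2/4}(\xi+m(\xi))^{-1/2}d\xi\to\kappa>1 .$$
We may therefore fix $\alpha$, and then $\eta\in(0,\frac12)$, so that $\Psi$ is defined on $[-2\eta,1+2\eta]$ and $\Psi(1+2\eta)<\kappa^2/4$.

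Let $d$ be the distance from $z$, and let $r<R_1/2$. For $0\le s\le1$ put
$$\sigma_s=s+\frac{R-d}r,\qquad\psi_s=r^2\Psi(\sigma_s),\qquad O_s=\{x\in M:-2\eta<\sigma_s<s+2\eta\}.$$
For $\lambda>0$ define
$$\Theta=\frac{\psi_s}h+\gamma(h),\qquad\gamma(h)=-\frac\epsilon h+\frac{2\epsilon}{h+\lambda}.$$
Here $\epsilon$ is a small positive multiple of $r^2$, independent of $s$ and $\lambda$. In particular we require
$$\psi_s\le\kappa^2r^2/4-2\epsilon\ \text{ on }O_s,\qquad\psi_s\le-2\epsilon\ \text{ where }\sigma_s\le-\eta.\tag{7}$$

**Step 2: a Carleman estimate.** In this step we use the Laplacian and volume of $g(t)$. Write $e^\Theta(\partial_h-\Delta)e^{-\Theta}=L_++L_-$, where
$$L_+=-\Delta-\ell,\qquad L_-=\partial_h+2\nabla\Theta\cdot\nabla+\Delta\Theta,$$
$$\ell=\partial_h\Theta+|\nabla\Theta|^2=r^2m(\Psi)h^{-2}+\gamma' .$$

Let $v$ be supported in $(0,h_1)\times O_s$ and vanish on $\partial M$. Integration by parts gives
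$$2\operatorname{Re}\iint L_+v\,\overline{L_-v}=\iint\Big[4\nabla^2\Theta(\nabla v,\nabla\bar v)+(\partial_h\ell+2\nabla\Theta\cdot\nabla\ell-\Delta^2\Theta)|v|^2\Big]-2\iint_{\partial M}\partial_\nu\Theta\,|\partial_\nu v|^2 .$$

We have $|\gamma'|\le3\epsilon h^{-2}$ and $|\gamma''|\le6\epsilon h^{-3}$. For small $\epsilon/r^2$, Step 1 therefore gives
$$\partial_h\ell+2\nabla\Theta\cdot\nabla\ell=r^2h^{-3}(mm')(\Psi)+\gamma''\ge c_0r^2h^{-3},$$
$$\nabla^2\Theta\ge-C_0r/h,\qquad\ell\le C_0r^2h^{-2}.$$
The constants $c_0,C_0>0$ do not depend on $r,s,\lambda,t,z,R$. Also
$$\|\nabla v\|^2\le\|L_+v\|\,\|v\|+C_0r^2h^{-2}\|v\|^2 .$$

Choose $r_0$ with $4C_0^2r_0\le c_0/2$, and fix $r<r_0$. For small $h_1$, these inequalities bound $\int(\|L_+v\|^2+h^{-3}\|v\|^2)\,dh$ by a constant times
$$\int\big(\|(L_++L_-)v\|^2+h^{-1}\|\partial_\nu v\|^2_{L^2(\partial M)}\big)\,dh.$$
Elliptic regularity gives $\|v\|_{H^2}\le C(\|L_+v\|+h^{-2}\|v\|)$. Replacing $-\Delta$ by $\mathcal H(h+it)$ changes $(L_++L_-)v$ by a term of norm at most
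$$C\big(h\|v\|_{H^2}+\|v\|_{H^1}+h^{-1}\|v\|\big).$$
The square of this is at most $Ch(\|L_+v\|^2+h^{-3}\|v\|^2)$, so it is absorbed when $h_1$ is small. Thus, uniformly in $s$ and $\lambda$,
$$\int h^{-3}\|v\|^2dh\le C\int\Big(\|e^\Theta(\partial_h+\mathcal H)e^{-\Theta}v\|^2+h^{-1}\|\partial_\nu v\|_{L^2(\partial M)}^2\Big)dh.\tag{8}$$
By density, (8) holds for $v\in L^2_h(D)\cap H^1_h(L^2)$ with the stated support.

**Step 3: a fixed gain in decay.** Put
$$I(s,\tau)=\int_0^{h_1}\|e^{(\psi_s+\tau)/h}u\|_{L^2(O_s)}^2\,dh.$$
We claim that
$$I(s,-\epsilon/2)<\infty\quad\Longrightarrow\quad I(s,\epsilon)<\infty.\tag{9}$$

Take a cutoff $\theta(x)$ supported in $O_s$ and equal to 1 where $-\eta\le\sigma_s\le s+\eta$. Take a cutoff $\chi_\delta(h)$ supported in $(\delta,h_1)$ and equal to 1 on $[2\delta,h_1/2]$. Apply (8) to $v=e^\Theta\theta\chi_\delta u$, and note that $\Theta\le(\psi_s+\epsilon)/h$.

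The following contributions are bounded independently of $\delta$ and $\lambda$.

- The boundary term, by (6) and (7).
- The commutator $[\mathcal H,\theta]u$ where $\sigma_s\le-\eta$, by (7) and $\|u\|_{H^2}\le C/h$.
- The same commutator where $\sigma_s\ge s+\eta$, that is, where $d\le R-\eta r$. Here (6) and Caccioppoli's inequality give $\int e^{2a/h}\|u\|^2_{H^1(d<R-\eta r)}dh<\infty$ for every $a<\kappa^2r^2/4$.
- The term containing $\chi_\delta'$ for $h\ge h_1/2$.

The remaining term, from $\delta<h<2\delta$, is at most $C_\lambda\delta^{-2}e^{-\epsilon/2\delta}I(s,-\epsilon/2)$.

Let $\delta\to0$, and then let $\lambda\to0$, so that $\Theta$ increases to $(\psi_s+\epsilon)/h$. This proves the required integrability where $\theta=1$. Elsewhere in $O_s$ it follows from (6) and (7). Hence (9) holds.

**Step 4: sliding the weight.** We have $I(0,-\epsilon/2)<\infty$, because $\psi_0\le0$ for $d\ge R$, while (6) applies for $d<R$.

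There is a fixed $\delta_0>0$ such that, for $s\le s'\le\min(1,s+\delta_0)$,
$$\psi_{s'}\le\psi_s+\epsilon\ \text{ on }O_s,\qquad\psi_{s'}\le0\ \text{ on }O_{s'}\setminus O_s.$$
So $I(s,\epsilon)<\infty$ implies $I(s',-\epsilon/2)<\infty$. Finitely many applications of (9) give $I(1,\epsilon)<\infty$.

Since $u(h)\to\phi$ in $L^2$, the function $\phi$ vanishes where $\psi_1\ge0$. It also vanishes for $d<R$, by (6). ∎

## 4. The support of an intertwiner

Consider a family of bounded operators
$$Q(t)=U_1(t,0)\tilde Q(t)U_2(0,t):L^2(M_2)\to L^2(M_1).$$
Define $\operatorname{supp}Q\subset(0,T)\times M_1\times M_2$ as follows. It is the complement of the union of all open sets $J\times X\times Y$ such that $1_XQ(t)1_Y=0$ for every $t\in J$.

We need two cases.

- **Case I.** $\tilde Q$ is constant. Put $S=\operatorname{supp}Q$.
- **Case II.** The two systems coincide, and $\tilde Q(t)=-i\int_0^tU(0,s)\rho(s)U(s,0)\,ds$ with $\rho\in C([0,T];L^\infty(M))$. Put $S=\operatorname{supp}Q\cup\{(t,x,x)\}$.

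Let $S_t\subset M_1\times M_2$ be the slice at time $t$. If a compact product $X\times Y$ misses $S_{t_0}$, then by compactness $1_XQ(t)1_Y=0$ for all $t$ near $t_0$.

**Proposition 8.** *If $(x,y)\in S_t$ and $x'\in M_1$, there is $y'\in M_2$ with*
$$(x',y')\in S_t,\qquad d_{2,t}(y,y')\le d_{1,t}(x,x').\tag{10}$$
*The same holds with the two factors exchanged.*

*Proof.* The last assertion follows by applying the first to $Q^*$. Fix a time $t_0$. Distances and balls without a time index refer to $t_0$.

**Step 1: a minimization.** Suppose first that $x$ lies in a small geodesic ball about $x'$ whose closure is in the interior of $M_1$. Fix $\kappa>1$. Let $(x_0,y_0)$ minimize
$$\kappa^4d_1(\cdot,x')+d_2(\cdot,y)$$
on $S_{t_0}$. The minimum is at most $\kappa^4d_1(x,x')$, so $x_0$ lies in the same ball. It suffices to show that $x_0=x'$, since (10) then follows as $\kappa\to1$.

Suppose $x_0\ne x'$. In Case II this forces $x_0\ne y_0$: otherwise moving both points toward $x'$ would lower the function.

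Take $z$ on the geodesic from $x_0$ to $x'$, at a small distance $R>0$ from $x_0$. Minimality and the triangle inequality give
$$\kappa^4d_1(\cdot,z)+d_2(\cdot,y_0)\ge\kappa^4R\quad\text{on }S_{t_0}.\tag{11}$$
Fix a neighborhood $Y_0$ of $y_0$. In Case II, choose $R$ and $Y_0$ so small that $B_1(z,R)$ and $Y_0$ have disjoint closures.

**Step 2: an almost holomorphic function.** Let $\phi_1,\phi_2$ be unit vectors supported in $B_1(z,R)$ and $Y_0$ respectively. For $0\le s\le h$ put
$$K_h(s+it)=\langle E_{1,t}(s)Q(t)E_{2,t}(h-s)^*\phi_2,\phi_1\rangle=\langle\mathcal U_1(s+it)\tilde Q(t)\,\mathcal U_2(h-s+it)^*\phi_2,\phi_1\rangle .$$
This function is bounded and continuous on the closed strip. We have
$$(\partial_s+i\partial_t)\big[\mathcal U_2(h-s+it)^*\big]=-\big(\bar\partial\,\mathcal U_2\big)(h-s+it)^* .$$
So (4) gives $\bar\partial K_h=O(e^{-c/h})$ in Case I.

In Case II there is the additional term
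$$\langle\rho(t)E_t(h-s)^*\phi_2,\ E_t(s)^*\phi_1\rangle.$$
It is exponentially small by (5), because the supports of $\phi_1$ and $\phi_2$ are separated.

In both cases $|\bar\partial K_h|\le Ce^{-c_1/h}$ for some $c_1\in(0,c]$, uniformly in $\phi_1$ and $\phi_2$.

**Step 3: transfer of decay.** Choose $r$ so small that $a:=\kappa^4r^2/4\le c_1$. Put
$$X=\overline{B}_1(z,R-r),\qquad Y=\overline{B}_2(y_0,\kappa^3r).$$
By (11), $X\times Y$ misses $S_{t_0}$. Choose an interval $J\ni t_0$ and a neighborhood $Y'\subset Y_0$ of $y_0$ such that, for $t\in J$,
$$1_XQ(t)1_Y=0,\qquad d_{2,t}(Y',M_2\setminus Y)\ge\kappa^2r .$$

If $\phi_1$ is supported in $X$ and $\phi_2$ in $Y'$, then (5) gives $|K_h(it)|\le Ce^{-a/h}$. Apply Lemma 6 with
$$F_t(w)=\langle\mathcal U_1(w+it)U_1(0,t)Q(t)\phi_2,\phi_1\rangle.$$
Taking the supremum over $\phi_1$ yields
$$\|E_{1,t}(h)Q(t)\phi_2\|_{L^2(X)}\le Ce^{-\kappa^2(\kappa r)^2/4h}\qquad(t\in J).$$

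Put $R'=R-(\kappa+1)r/2$. After shrinking $J$, we have $\hat B_t(z,R')\subset X$, and $\hat B_t(z,R'+\kappa r)$ contains a fixed neighborhood $X'$ of $x_0$.

For small $r$, Lemma 7 applies with radius $R'$ and depth $\kappa r$. Its boundary term is absent. We obtain $1_{X'}Q(t)1_{Y'}=0$ for $t\in J$. This contradicts $(t_0,x_0,y_0)\in\operatorname{supp}Q$.

**Step 4: arbitrary points.** For interior $x,x'$, apply the local result successively along interior curves whose lengths tend to $d_1(x,x')$, and use compactness.

Since $\partial M_1$ has measure zero, every point of $S$ is a limit of points of $S$ whose $M_1$ coordinate is interior. The remaining cases of (10) follow by taking limits. ∎

**Corollary 9 (unique continuation).** *A free solution that vanishes on a nonempty open subset of $(0,T)\times M$ is zero.*

*Proof.* If $v\ne0$, apply Case I to $Q(t)=\langle\cdot,v(t)\rangle v(t)$. Every $S_t$ is nonempty, so by (10) it projects onto $M$. Hence $v$ cannot vanish on an open set. ∎

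Fix $t$. Call $(p,p')\in S_t$ *simple* if no other point of $S_t$ has first coordinate $p$ or second coordinate $p'$.

**Lemma 10.** *Let $\dim M_1=\dim M_2$. Assume one of the following:*

- *the systems share $\Gamma$, and $(p,p)$ is simple for every $p\in\Gamma$;*
- *the first coordinates of simple pairs cover a nonempty open subset of $M_1$.*

*Then $S_t$ is the graph of a distance-preserving bijection.*

*Proof.* If $(p,p')$ is simple, the two halves of Proposition 8 give
$$d_1(x,p)=d_2(y,p')\qquad\text{for all }(x,y)\in S_t.\tag{12}$$
It follows that the simple pairs form a closed set. They are the graph of a distance-preserving map $\Phi$ on a closed set $Z\subset M_1$. Let $\Omega$ be the interior of $Z\setminus\partial M_1$.

Under the first hypothesis, fix $p_0\in\Gamma$. Points near $p_0$ in either manifold are distinguished by their distances to points of $\Gamma$, since those distances give their boundary normal coordinates. By (12), all pairs whose first coordinate is near $p_0$ are simple. So $\Omega\ne\emptyset$ under either hypothesis.

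Suppose $\Omega$ is not the whole interior. Then there is a small interior geodesic ball $B_1(p,R)\subset\Omega$ with a point $x_0\notin\Omega$ on its boundary. Put $y_0=\Phi(x_0)$. By Proposition 8 and (12), $\Phi$ maps $B_1(p,R)$ homeomorphically onto $B_2(\Phi(p),R)$. The latter ball therefore contains no point of $\partial M_2$.

We claim that $y_0$ is interior. Let $\gamma$ be the unit-speed geodesic with $\gamma(0)=p$ and $\gamma(R)=x_0$. If $y_0\in\partial M_2$, then $\Phi\circ\gamma$ is a shortest path to the boundary, so it meets the boundary normally. Choose $y_\epsilon$ with $(\gamma(R+\epsilon),y_\epsilon)\in S_t$. By (12),
$$d_2(y_\epsilon,y_0)=\epsilon,\qquad d_2\big(y_\epsilon,\Phi(\gamma(R-\epsilon))\big)=2\epsilon .$$
In boundary normal coordinates, the first equality bounds the second distance by $(\sqrt2+o(1))\epsilon$. This contradiction proves the claim.

Near an interior point, distances to the points of any nearby open set distinguish points. Indeed, if $p\ne x$ are close, then $x=\exp_p(-d\,\nabla d)$, where $d=d(\cdot,x)$ and $\nabla d$ are evaluated at $p$.

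Apply this near $x_0$ and $y_0$, using the two balls. By (12), all pairs whose first coordinate is near $x_0$ are simple. This contradicts $x_0\notin\Omega$.

Hence $Z=M_1$. Proposition 8 shows that $\Phi$ is onto. ∎

## 5. The boundary step

Let $H^\top$ be the formal transpose of $H$ with respect to $\mu$. For a free solution $v$ and $\chi\in C^\infty(M)$,
$$\int_{\partial M}(Nv)\chi=\int_Mv\,H^\top\chi\,\mu-i\partial_t\int_Mv\chi\,\mu .\tag{13}$$
For initial data in $D$ this is Green's formula. For initial data in $L^2$ it defines $Nv$ as a distribution, by continuity.

**Lemma 11.** *Let two systems share $\Gamma$. Let $p\in\Gamma$, and let $Y$ be an open neighborhood of $p$ in $M_2$. There is a neighborhood $X$ of $p$ in $M_1$ with the following property. Suppose free solutions $v_1,v_2$ satisfy $N_1v_1=N_2v_2$ on $J\times\Gamma$ for an open interval $J$. If $t_0\in J$ and $v_2(t_0)=0$ on $Y$, then $v_1(t_0)=0$ on $X$.*

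*Proof.* In this proof, *exponentially small* means $O(e^{-c'/h})$ with $c'>0$ depending only on the systems, $p$ and $Y$.

Put $u_j(\zeta)=\mathcal U_j(\zeta)v_j(0)$. For $u\in D$, define $\mathcal N(\zeta)u$ by
$$\int_{\partial M}(\mathcal Nu)\chi=\int_M(u\,\mathcal H^\top\chi-\chi\,\mathcal Hu)\,\mu.$$
It equals $\partial_\nu u$ times a nowhere vanishing density, which is $C^1$ in $\zeta$ with values in $C^2$. Fix $\theta\in C_c^\infty(\Gamma\cap Y)$ equal to 1 near $p$, and set
$$\mathcal E=\theta(\mathcal N_1u_1-\mathcal N_2u_2).$$

Let $\chi$ be smooth on $\partial M_1$, with $H^2$ norm at most 1. Extend $\theta\chi$ to functions $\chi_j$ bounded in $H^2(M_j)$. Define
$$\alpha=\int u_1\chi_1\,\mu_1-\int u_2\chi_2\,\mu_2,\qquad\beta=\int u_1\mathcal H_1^\top\chi_1\,\mu_1-\int u_2\mathcal H_2^\top\chi_2\,\mu_2 .$$
Both functions are bounded and continuous, and $\bar\partial\alpha,\bar\partial\beta=O(e^{-c/h})$. By (13), $i\partial_t\alpha(it)=\beta(it)$ on $J$. Therefore
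$$F(h+it)=\alpha(h+it)-\alpha(it)+\int_0^h\beta(s+it)\,ds$$
satisfies
$$F(it)=0,\qquad\partial_hF=\int_\Gamma\mathcal E\chi,\qquad\bar\partial F=\bar\partial\alpha+\int_0^h\bar\partial\beta\,ds=O(e^{-c/h}).$$
Apply Lemma 6 on a smaller interval, with $F_t(w)=F(w+it)$ and $K_h=F$. It gives $F(h+it_0)=O(e^{-c/h})$, uniformly in $\chi$.

Now fix $t=t_0$. We have $\|u_j\|_{H^2}+\|\partial_hu_j\|\le C/h$. Interpolation to $H^{7/4}$ and the trace theorem give
$$\|\mathcal E(h')-\mathcal E(h)\|_{L^2}\le C(h'-h)^{1/8}/h\qquad(h<h').$$
Compare $\partial_hF$ with its difference quotient of step $e^{-c/4h}$. This shows that $\mathcal E$ is exponentially small in $H^{-2}$. Since $\|\mathcal E\|_{H^{1/2}}\le C/h$, it is also exponentially small in $L^2$.

By (5), $u_2$ is exponentially small in $L^2$ near $\operatorname{supp}\theta$. The same interpolation shows that $\theta\mathcal N_2u_2$ is exponentially small. Hence $\partial_\nu u_1$ is exponentially small in $L^2$ near $p$.

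Finally, take $z$ on the exterior normal at $p$, at a small distance $R$. Then $\hat B_{t_0}(z,R)$ misses $M_1$. Lemma 7, with $\kappa=2$ and small $r$, gives $v_1(t_0)=0$ within distance $r$ of $p$. Both $R$ and $r$ can be chosen independently of $t_0$ and of the solutions. ∎

## 6. Proof of Theorem 1

**Step 1: a unitary intertwiner.** If $f$ is supported in $(0,t_1)\times\Gamma$ and $v$ is free, then (3) gives
$$\langle u^f(t_1),v(t_1)\rangle=-i\iint f\,\overline{Nv}.\tag{14}$$
Suppose this vanishes for all such $f$. Lemma 11 with $v_2=0$, followed by Corollary 9, gives $v=0$. So these states $u^f(t_1)$ are dense in $L^2$.

By (3), the map $\Lambda$ determines $\langle u^f(t),u^{f'}(t)\rangle$ for all $f$, $f'$ and $t$. Hence
$$W(t)u_2^f(t)=u_1^f(t)$$
defines a unitary operator for each $0<t<T$.

Using inputs supported before $t_1$, we obtain
$$W(t)U_2(t,t_1)=U_1(t,t_1)W(t_1)\qquad(t>t_1).$$
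So $W$ falls under Case I. By (14), free solutions $v_2$ and $Wv_2$ have the same conormal derivative on $(0,T)\times\Gamma$.

**Step 2: the isometries.** Lemma 11 shows that $(p,y)\notin S_t$ whenever $p\in\Gamma$ and $y\ne p$. Applied to $W^*$, it shows that $(x,p)\notin S_t$ for $x\ne p$. Since $S_t$ is nonempty, Proposition 8 implies that $(p,p)$ belongs to $S_t$ and is simple.

By Lemma 10, $S_t$ is the graph of a distance-preserving bijection $\Phi_t$ fixing $\Gamma$. By the Myers–Steenrod theorem, $\Phi_t$ is a Riemannian isometry of the interiors.

Near $\Gamma$, $\Phi_t$ is the identity in the boundary normal coordinates of $g_1(t)$ and $g_2(t)$. So it is jointly smooth in $(t,x)$ there. The identity
$$\Phi_t(\exp_x\xi)=\exp_{\Phi_t(x)}\big(d\Phi_t(x)\xi\big)$$
propagates joint smoothness throughout the interior. Along short geodesics transversal to the boundary, it also gives smoothness up to the boundary. The same argument applies to $\Phi_t^{-1}$.

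**Step 3: the gauge.** The operator $W(t)(\Phi_t^*)^{-1}$ on $L^2(M_1)$ vanishes between any two disjoint compact sets. By inner regularity it commutes with every $1_X$. It is therefore multiplication by a function $b(t)$, which is bounded locally uniformly in $t$.

Duhamel's formula gives $P_1Ww=WP_2w$ in distributions, for interior test functions $w$. Because each $\Phi_t$ is an isometry,
$$\Phi^*P_2(\Phi^*)^{-1}=P_1+Z+z_0,$$
where $Z$ is a smooth complex vector field in the space variables and $z_0$ is a smooth function. Compare this with
$$P_1(bw)=bP_1w+2\nabla b\cdot\nabla w+(P_1b-bP_11)w.\tag{15}$$
We obtain
$$2\nabla b=bZ,\qquad P_1b-bP_11=z_0b.$$

Substituting the first equation in the second shows that $\partial_tb$, like $\nabla b$, is a smooth multiple of $b$. All derivatives of $b$ are therefore bounded on compact time intervals, so $b$ is smooth up to the boundary.

Unitarity gives $|b|^2\mu_1=\Phi_t^*\mu_2$, so $b$ never vanishes. Taking boundary values in $Wu_2^f=u_1^f$ gives $b=1$ on $\Gamma$.

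If $u$ vanishes near a point of $\Gamma$ on the boundary, then $N_1Wu=N_2u$ there, because $\Phi_t$ preserves the normal and the density at that point. The same equality holds for $u=u_2^f$, by hypothesis. Locally, every smooth $u$ is a sum of functions of these two kinds. ∎

## 7. The nonlinear problem

For $f'\in C_c^\infty((0,T)\times\Gamma)$, let $v^{f'}$ solve $Pv=0$ with boundary value $f'$ and $v(T)=0$.

**Proposition 12.** *Let $\rho\in C^\infty([0,T]\times M;\mathbb C)$ vanish for $t\le\delta$, where $\delta>0$. If $\iint\rho\,u^f\overline{v^{f'}}\,\mu\,dt=0$ for all $f$ and $f'$, then $\rho=0$.*

*Proof.* Enlarge $M$ to $\tilde M$ by pushing the boundary slightly outward over a small disc compactly contained in $\Gamma$. Extend the coefficients by a fixed Seeley extension operator in $x$, which preserves (1). Extend $\rho$ by zero, and let $\omega$ be the interior of $\tilde M\setminus M$. From now on $U$ is the propagator on $\tilde M$.

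For $F\in C_c^\infty((0,T)\times\omega)$ put
$$u_F(t)=-i\int_0^tU(t,s)F(s)\,ds,\qquad w_F(t)=-i\int_0^tU(t,s)\rho(s)u_F(s)\,ds.$$

Forward and backward solutions with sources in $\omega$ restrict to solutions on $M$ whose boundary values are supported in $\Gamma$. By causality, these boundary values can be cut off near $t=T$ and $t=0$ respectively, without changing the product of the two solutions. The hypothesis and duality therefore give
$$w_F=0\quad\text{on }(0,T)\times\omega.$$

Let $Q$ be the family of Case II associated with $\rho$. Splitting a double integral along its diagonal gives
$$Q(t)u_F(t)-w_F(t)=-i\int_0^tU(t,s)Q(s)F(s)\,ds.\tag{16}$$

If $F$ is supported in $t<\delta$, the right side of (16) is zero. By Corollary 9, the corresponding states $u_F(t)$ are dense for $t\ge\delta$. Since also $Q(t)=0$ for $t\le\delta$, we get $1_\omega Q(t)=0$ for all $t$.

For general $F$, the right side of (16) now vanishes on $\omega$. For $t$ near $T$ it is a free solution, so Corollary 9 shows that it is zero there. Since $F$ is arbitrary, $Q(s)1_\omega=0$ for all $s$.

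Thus $(x,x)$ is simple for every $x\in\omega$. By Lemma 10, $S_t$ is a graph. It contains the diagonal, so it equals the diagonal. As in Section 6, $Q$ is multiplication by a bounded function $b$.

The definition of $Q$ gives $P(bw)=bPw+\rho w$ for test functions $w$. By (15), $\nabla b=0$. Since $b=0$ on $\omega$, we conclude that $b=0$, and hence $\rho=0$. ∎

**Proof of Theorem 2.** Differentiating the data at $\varepsilon=0$ gives $\Lambda_1=\Lambda_2$, so Theorem 1 applies. Use $W$ to transfer the second equation to $M_1$. Its linear part becomes $P_1$, its data on $\Gamma$ are unchanged, and its nonlinear potential becomes
$$\tilde G(t,x,z)=G_2\big(t,\Phi_t(x),z/b(t,x)\big).$$
All the forward solutions vanish near $t=0$, and we may replace $T$ by any smaller time. So the endpoints of the interval cause no difficulty.

Suppose the Taylor series differ. Then, for some $k\ge2$,
$$z(G_1-\tilde G)=\sum_{j=1}^kc_j(t,x)z^j\bar z^{k-j}+O(|z|^{k+1}),$$
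where the $c_j$ are not all zero.

Let $u,\tilde u$ be the two solutions with input $\varepsilon f$. Then
$$P_1(u-\tilde u)=(G_1-\tilde G)(t,x,u)\,u+O(\varepsilon|u-\tilde u|).$$
Hence $u-\tilde u=O(\varepsilon^k)$ in $L^\infty_tL^2_x$.

The difference $u-\tilde u$ vanishes on $\partial M_1$, and its conormal derivative vanishes on $\Gamma$. By (3), $\iint P_1(u-\tilde u)\overline{v^{f'}}=0$. Divide by $\varepsilon^k$ and let $\varepsilon\to0$:
$$\sum_{j=1}^k\iint c_j\,(u^f)^j\,\big(\overline{u^f}\big)^{k-j}\,\overline{v^{f'}}=0 .$$

Replacing $f$ by $e^{i\vartheta}f$ shows that each summand vanishes. Next replace $f$ by $f+\lambda f_1$ and take the complex derivative $\partial_\lambda$ at $\lambda=0$. This gives the hypothesis of Proposition 12 for
$$\rho=c_j(u^f)^{j-1}\big(\overline{u^f}\big)^{k-j}.$$
This function vanishes near $t=0$, because $k\ge2$. So $\rho=0$, and therefore $c_ju^f=0$ for every $f$. The states $u^f(t)$ are dense, so every $c_j$ is zero. This is a contradiction. ∎

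**Proof of Corollary 3.** An isometry between connected Euclidean domains is the restriction of a rigid motion. If it fixes $\Gamma$ and its inward normal, it is the identity.

In (a) this gives $\Phi_t=\mathrm{id}$ and $|b|=1$, and the two formulas follow from Theorem 2. Under the extra assumptions, write $b=e^{i\vartheta}$ near a point of $\Gamma$, with $\vartheta=0$ on $\Gamma$. Then $\vartheta$ is harmonic with zero Cauchy data, so $A_1=A_2$ near that point. The field $A_1-A_2$ is closed and divergence free, hence real analytic in $x$. So it vanishes everywhere, and $b=1$.

In (b), pull the equation back to a fixed domain, multiplying the solution by the square root of the Jacobian. The resulting Hamiltonian is formally self-adjoint and its coefficients satisfy (1). Theorem 1 gives an isometry $\Omega_1(t)\to\Omega_2(t)$ fixing $\Gamma$, which must be the identity. ∎
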